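\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb,enumitem}
\usepackage[centering,vscale=0.75,hscale=0.72]{geometry}
\usepackage[hidelinks]{hyperref}
\setlist[enumerate]{label=(\arabic*),itemsep=0pt,topsep=3pt}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bbP}{\mathbb P}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cV}{\mathcal V}
\newcommand{\cY}{\mathcal Y}
\newcommand{\tW}{\widetilde W}
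\newcommand{\tk}{\widetilde\kappa}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\LF}{\mathsf{LF}}
\newcommand{\dbb}[1]{[\![#1]\!]}
\DeclareMathOperator{\Hdg}{Hdg}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\GL}{GL}

\title{\large\bfseries INTEGRAL ATOMS OF FIVEFOLDS AND\\ THE FIRST STABILIZATION OF CUBIC FOURFOLDS}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{quotation}\small
\textbf{Abstract.} Let $X$ be a smooth complex cubic fourfold. We prove that if $X\times\bbP^1$ is rational, then $X$ has an associated K3 surface in the integral sense of Hassett. In particular $X\times\bbP^1$ is irrational when $X$ is very general, and when $X$ is very general among the cubics containing a plane. We also prove that a very general $X$ is determined, among smooth cubic fourfolds, by the function field of $X\times\bbP^1$. The proofs use integral Hodge lattices extracted from the monodromy of the quantum connection of a fivefold. These lattices are additive under blowups, and their construction does not assume that quantum cohomology converges.
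\end{quotation}

\tableofcontents

\section{Introduction}

Katzarkov, Kontsevich, Pantev and Yu proved that a very general cubic fourfold is irrational \cite[Theorem 6.8]{KKPY}. Their invariants, the Hodge atoms, combine Hodge theory with Iritani's blowup formula for quantum cohomology \cite{Ir1}. Gu\'er\'e \cite{Gu1} then showed that a rational cubic fourfold has the rational transcendental Hodge structure of a K3 surface, and Fay \cite{Fay} added arithmetic obstructions. An integral invariant of fourfolds was introduced in \cite{OAI}, where it is used to show that a very general member of a Hassett divisor of large admissible discriminant is irrational. Gu\'er\'e \cite{Gu2} derived this invariant from Iritani's formula and proved that every rational cubic fourfold has an associated K3 surface over $\Z$.

These results concern the fourfold $X$ itself. We show that the K3 obstruction survives, in its integral form, on the fivefold $X\times\bbP^1$. The closest results for products concern threefolds: Gong and Xu \cite{GX} proved that the product of a smooth cubic threefold with $\bbP^1$ is irrational, see also \cite{CCKKM}.

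\medskip

Let us describe the argument. A birational map between fivefolds involves blowups along threefolds $Z\subset W$, and this causes two difficulties. First, the possible centers are not classified. We avoid a classification by using only the transcendental even cohomology of $Z$. On this space quantum multiplication depends only on the maximal rationally connected fibration of $Z$.

The second difficulty is more serious. In dimension four, the quantum blowup decomposition agrees with the classical one on transcendental classes, because those classes restrict to zero on the center \cite{Gu2}. In dimension five, the restriction $H^4_\tr(W)\to H^4_\tr(Z)$ need not vanish. The eigenspaces of quantum multiplication then move with the parameters, and they carry no evident lattice.

We recover lattices from monodromy. Let $W$ be a rationally connected fivefold, and let $\kappa$ be quantum multiplication by the Euler vector field on $H^4_\tr(W)\oplus H^6_\tr(W)$. Dubrovin's second structure connection \cite{Du} induces a differential equation in a variable $\lambda$. It is singular at the eigenvalues of $\kappa$, and its space of solutions at $\lambda=\infty$ is $H^4_\tr(W)$. For the fivefolds that concern us, each local monodromy is either trivial or a reflection in a sub-Hodge structure of $H^4(W,\Z)$, orthogonal for the form
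\[
\langle x,x'\rangle=\tfrac12\int_W c_1(W)\,x\,x'.
\]
The formal sum of the resulting Hodge lattices is the \textbf{lattice formula} $\LF(W)$. It is an integral counterpart of the chemical formula of \cite{KKPY}. We prove that
\[
\LF(X\times\bbP^1)=2\,[T(X)],
\]
where $T(X)$ is the transcendental lattice. We also prove that a blowup adds to $\LF$ either nothing or $2\,[T(S)(-1)]$ for a surface $S$. Weak factorization then gives the main results.

\begin{theorem*}[see Theorem \ref{thm:main}]
Let $X$ be a smooth complex cubic fourfold. If $X\times\bbP^1$ is rational, then there are a projective K3 surface $S$ and an integral Hodge isometry $T(X)\cong T(S)(-1)$. Equivalently, $X$ lies in a Hassett divisor $\cC_d$ with $d$ admissible. In particular, $X\times\bbP^1$ is irrational for a very general $X$, and for a very general member of every non-admissible Hassett divisor.
\end{theorem*}

\begin{theorem*}[see Theorem \ref{thm:cancel}]
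Let $X$ and $X'$ be smooth cubic fourfolds, and suppose that $X$ lies in no Hassett divisor. If $X\times\bbP^1$ and $X'\times\bbP^1$ are birational, then $X\cong X'$.
\end{theorem*}

The first theorem contains the results of \cite[Theorem 6.8]{KKPY} and \cite{Gu1,Gu2} on cubic fourfolds. It says nothing about the admissible divisors treated in \cite{OAI}. The statement one would most like is that a very general cubic fourfold is not stably rational. We do not prove this, and we do not decide whether $X\times\bbP^2$ is rational; see Remark \ref{rem:limit}.

The expectation that atoms have integral refinements goes back to \cite[\S6.4]{KKPY}. The monodromy of the second structure connection under the blowup of a point was studied by Milanov and Xia \cite{MX}. We do not use these works in the proofs.

\medskip

Section \ref{sec:conn} introduces the connection and computes quantum multiplication for threefolds. Section \ref{sec:mono} defines the monodromy for formal parameters and shows that it does not depend on them. Section \ref{sec:blow} compares the monodromy of a fivefold with that of its blowup. Section \ref{sec:atoms} constructs the lattice formula, and Section \ref{sec:appl} gives the applications.

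\subsection*{Notation and conventions}

Varieties are smooth and projective over $\C$. Integral cohomology is taken modulo torsion.

\begin{description}[style=multiline,leftmargin=6em,itemsep=0pt]
\item[$\Hdg(Y)$] the complex span of the rational Hodge classes of $Y$.
\item[$H^{2k}_\tr(Y)$] the classes in $H^{2k}(Y,\C)$ orthogonal to $\Hdg(Y)$. Its lattice of integral classes is $H^{2k}_\tr(Y,\Z)$.
\item[$M(Y)$] the sum $\bigoplus_k H^{2k}_\tr(Y)$, with the Poincar\'e pairing $(\ ,\ )$.
\item[$T(S)$, $T(X)$] the Hodge lattices $H^2_\tr(S,\Z)$ of a surface and $H^4_\tr(X,\Z)$ of a fourfold.
\item[$T(S)(-1)$] the Tate twist of $T(S)$, with the opposite quadratic form.
\item[$\cO$, $K$] the ring $\C\dbb{\eps}$ and its fraction field. We replace $\eps$ by a root whenever convenient.
\item[$\cC_d$] the Hassett divisor of discriminant $d$ \cite{Ha}. It is \textbf{admissible} if $d$ is not divisible by $4$, by $9$, or by an odd prime congruent to $2$ modulo $3$.
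\end{description}

\section{The transcendental quantum connection}\label{sec:conn}

\subsection{Quantum multiplication on transcendental classes}

Let $Y$ be a variety of dimension $n$. We consider its big quantum product $\star$, with Novikov variables $Q^\beta$ indexed by numerical curve classes, at a parameter $\tau=\sum\tau_k\in\Hdg(Y)$, where $\tau_k\in H^{2k}(Y)$. Quantum multiplication by a Hodge class commutes with the Hodge group, so it preserves $M(Y)$. On $M(Y)$ put
\[
\kappa=\Big(c_1(Y)+\sum_k(1-k)\tau_k\Big)\star,\qquad
\Phi=(d\log Q+d\tau)\star,\qquad
\mu=\frac{\deg-n}{2}.
\]
The operators $\kappa$ and $\Phi$ are self-adjoint, and $\mu$ is skew-adjoint. The quantum connection is $d+z^{-1}\Phi+(\mu-z^{-1}\kappa)\,dz/z$. Its flatness amounts to
\begin{equation}\label{eq:flat}
d\Phi=0,\qquad \Phi\wedge\Phi=0,\qquad[\Phi,\kappa]=0,\qquad d\kappa=\Phi+[\Phi,\mu].
\end{equation}
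By the divisor and dimension axioms, the entries of $\kappa$ have the form
\begin{equation}\label{eq:series}
\sum_{\beta\text{ effective}}Q^\beta e^{\tau_1\cdot\beta}f_\beta(\tau_0,\tau_2,\dots,\tau_n),\qquad f_\beta\text{ polynomials}.
\end{equation}
Moreover, the \textbf{rescaling} $Q^\beta\mapsto a^{c_1\cdot\beta}Q^\beta$, $\tau_k\mapsto a^{1-k}\tau_k$ replaces $\kappa$ by $a\cdot a^{-\mu}\kappa a^{\mu}$.

\begin{definition}
An \textbf{arc} for $Y$ is a pair $(Q,\tau)$, where $Q\colon N_1(Y)\to K^\times$ is a homomorphism and $\tau\in\Hdg(Y)\otimes K$. We require that, after rescaling by a power of $\eps$, the valuation of $Q$ is an ample class and $\tau\in\Hdg(Y)\otimes\cO$.
\end{definition}

The series \eqref{eq:series} converge along an arc. Let $\cK(Y)\subset\End M(Y)$ be the irreducible variety cut out by the polynomial relations among the entries of $\kappa$. Let $\cK^\circ(Y)$ be the open subset where the number of distinct eigenvalues is maximal. An arc is \textbf{generic} if it gives a $K$-point of $\cK^\circ(Y)$.

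\subsection{Tame varieties}

For the rest of this section, $Y$ is a threefold or a rationally connected fivefold. Then
\[
M(Y)=V\oplus V',\qquad V=H^{n-1}_\tr(Y),\quad V'=H^{n+1}_\tr(Y).
\]
The two summands are isotropic and dual to each other. The projector onto $V$ is $p=\frac12-\mu$.

\begin{definition}\label{def:tame}
Let $u$ be an eigenvalue of $\kappa$, with generalized eigenspace $N$ and spectral projector $P$.
\begin{enumerate}
\item We call $u$ \textbf{reflective} if $\kappa=u$ on $N$ and $P\mu P=0$.
\item We call $u$ \textbf{apparent} if $N_+=\ker(\kappa-u)\cap V'$ has dimension at least $\frac12\dim N$.
\end{enumerate}
The variety $Y$ is \textbf{tame} if every eigenvalue at the generic point of $\cK(Y)$ is reflective or apparent.
\end{definition}

The pairing is nondegenerate on $N$. In the apparent case $N_+$ is therefore Lagrangian in $N$. In the reflective case $PpP=P/2$, so $N\cap V'=0$. Hence the two cases exclude each other.

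The spectral projectors are regular on a finite \'etale cover of $\cK^\circ(Y)$, and both conditions are closed there. Thus tameness can be tested on any Zariski dense set of generic arcs, and it then holds at every generic arc.

\begin{lemma}\label{lem:threefold}
Let $Z$ be a threefold with $M(Z)\neq0$. Then $Z$ is tame. More precisely:
\begin{enumerate}
\item If $Z$ is not uniruled, then $\kappa$ has a single eigenvalue, which is apparent.
\item Suppose $Z$ is uniruled, and let $f\colon Z\dashrightarrow S$ be its maximal rationally connected fibration. Then $S$ is a surface with $p_g>0$, and the general fiber $F$ is a rational curve with $c_1(Z)\cdot F=2$. Pullback gives an isomorphism $f^*\colon T(S)\to H^2_\tr(Z,\Z)$, and $f^*\sigma\cup f^*\sigma'=(\sigma\cdot\sigma')[F]$. Generically $\kappa$ has two eigenvalues. Both are reflective, of multiplicity $\dim V$.
\end{enumerate}
\end{lemma}

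\begin{proof}
A class $\sigma\in V$ has degree zero on all curves. By the divisor axiom, $a\star\sigma=a\cup\sigma$ for every $a$. In particular $\kappa\sigma=\tau_0\sigma+c_1\sigma$.

(1) For $\beta\ne0$, the evaluation maps on stable maps of class $\beta$ land in a closed subset of dimension at most two. A class in $V'$ restricts to zero on this subset, since it is orthogonal to the classes of surfaces. Hence $\kappa=\tau_0$ on $V'$.

(2) We have $h^{2,0}(Z)>0$, and holomorphic forms on $Z$ come from $S$. So $S$ is a surface with $p_g>0$. The map $f$ is almost holomorphic, which gives the assertions about $F$. Blowing up $Z$ does not change $H^2_\tr(Z,\Z)$, so in proving the assertions about $f^*$ we may assume that $f$ is a morphism. The product formula is then clear, and $f^*$ is an isomorphism over $\Q$.

For integrality it suffices to show that $f_*$ is surjective on $H_2(-,\Z)$. Represent a class on $S$ by a real surface meeting the discriminant transversally at finitely many general points. By Tsen's theorem the fibers over these points have components of multiplicity one, so there are local sections near them. These extend over the whole real surface, because the smooth fibers are simply connected.

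Return to the original $Z$. The product formula shows that $c_1\colon V\to V'$ is an isomorphism. Let $c$ be the $H^0$-component of $\mathsf{Eu}\star c_1$, where $\mathsf{Eu}$ is the Euler vector field. Then $\kappa(c_1\sigma)=(\mathsf{Eu}\star c_1)\cup\sigma$. By self-adjointness its $V'$-component is $\tau_0c_1\sigma$. Hence
\[
(\kappa-\tau_0)\sigma=c_1\sigma,\qquad(\kappa-\tau_0)(c_1\sigma)=c\,\sigma .
\]
The only rational curve through a very general point of $Z$ is a fiber of $f$, and its normal bundle is trivial. So the coefficient of $Q^F$ in $c$ at $\tau=0$ is $4$, and $c\ne0$. The eigenvalues are $\tau_0\pm\sqrt c$, with eigenspaces $(\pm\sqrt c+c_1)V$. The operator $\mu$ exchanges these two spaces, so both eigenvalues are reflective.
\end{proof}

\subsection{The second structure connection}

Introduce a variable $\lambda$, and put $G=(\lambda-\kappa)^{-1}$ and $\theta=d\lambda-\Phi$. The system
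\[
\cM(Y)\colon\qquad dI=\theta\,G\,p\,I,\qquad I\in M(Y),
\]
is integrable by \eqref{eq:flat}. It is a second structure connection in the sense of \cite{Du}. The constant vectors in $V'$ are solutions. The quotient by them is the connection
\[
\cV(Y)\colon\qquad dx=p\,\theta\,G\,x,\qquad x\in V.
\]
We have $p\theta G|_V=d\lambda/\lambda+O(\lambda^{-2})\,d\lambda+O(\lambda^{-1})$. In the frame $\lambda V$, the connection therefore extends across $\lambda=\infty$ and is trivial along it. The \textbf{value at infinity} $\lim x/\lambda$ identifies the solutions near $\lambda=\infty$ with the constant vector space $V$.

Changing $\tau_0$ only translates $\lambda$. Rescaling by $a$, together with $\lambda\mapsto a\lambda$, multiplies the solutions by $a$. Both operations preserve values at infinity.

\begin{lemma}\label{lem:local}
\begin{enumerate}
\item The form $(x,Gx')$ on $\cV(Y)$ is horizontal. On values at infinity it equals $\int_Yc_1xx'$.
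\item At a reflective eigenvalue, $\cV(Y)$ has a regular singularity. The local monodromy is an involution whose $(-1)$-eigenspace has dimension $\dim N$.
\item At an apparent eigenvalue, $\cV(Y)$ has a regular singularity with trivial local monodromy.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By \eqref{eq:flat}, $dG=-G(\theta+[\theta,\mu])G$. The adjoint of $p$ is $1-p$, and $p\theta+\theta(1-p)=\theta+[\theta,\mu]$. This proves horizontality. At infinity the form is $(x,\kappa x')$. The last identity in \eqref{eq:flat} shows that this is constant for $x,x'\in V$, so it equals its classical term.

For the other parts it suffices to consider the $\lambda$-direction, since the regularity of an integrable connection along a divisor can be tested with a transversal derivation.

(2) The pole at $u$ is simple, with residue $pP|_V$. As $PpP=P/2$, the residue is one half of a projector of rank $\dim N$.

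(3) The dual system is $\partial_\lambda y=-(1-p)Gy$, with $y\in V'$. For $y\in V'$, the vector $Py$ is orthogonal to $N_+$, hence lies in $N_+$. So the pole is simple, with residue $-P|_{V'}$, and $P|_{V'}$ is a projector onto $N_+$. The exponents are $0$ and $-1$. The larger exponent gives power series solutions with any initial value in $V'\cap\ker P$. For $y\in N_+$, the function $y/(\lambda-u)$ is an exact solution. Together these form a basis of meromorphic solutions.
\end{proof}

\section{Monodromy of formal families}\label{sec:mono}

The coefficients of $\cV(Y)$ are formal series. Its monodromy can nevertheless be defined, by the logarithmic Riemann--Hilbert construction of Kato and Nakayama \cite{KN}. For the use of this construction over formal Laurent series, compare \cite{AT2}.

\subsection{Local systems attached to regular formal connections}\label{ssec:RH}

Let $R$ be a formal power series ring over $\C$, and let $\cY$ be a regular integral scheme, projective over $R$. Let $D\subset\cY$ be a strict normal crossings divisor, such that the closed fiber $\cY_0$ is a union of components of $D$. Let $\cY^{\log}$ be the Kato--Nakayama space of $\cY_0$ with the log structure given by $D$. Its points are the points of $\cY_0(\C)$, together with an argument for the equation of each branch of $D$ through the point.

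Consider an integrable connection on $\cY\setminus D$, with respect to continuous $\C$-derivations, which is regular along $D$. It has a Deligne extension, a vector bundle with logarithmic poles and nonresonant residues. The formal normal form that gives local freeness is \cite[Theorem 4.1.4]{Ke1}.

The infinitesimal neighborhoods of $\cY_0$ are projective $\C$-schemes. Let $\widehat\cO$ be the inverse limit of their sheaves of holomorphic functions. Choose local coordinates with $D=\{y_1\cdots y_l=0\}$. The usual normalization, carried out order by order along $\cY_0$, gives a frame over $\widehat\cO$ in which the connection is $d+\sum C_i\,d\log y_i$, with commuting constant matrices $C_i$. Hence the solutions with coefficients in $\widehat\cO[y_i^{c},\log y_i]$, $c\in\C$, form a local system $L$ of full rank on $\cY^{\log}$. The normal form gives the following properties.

\begin{enumerate}[label=(\alph*)]
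\item The construction is a tensor functor, preserves injections, and commutes with pullback of pairs $(\cY,D)$.
\item The monodromy around the branch $y_i=0$ is $\exp(-2\pi\sqrt{-1}\,C_i)$.
\item If the connection has no pole along a component of $\cY_0$, then over that component $L$ is identified, by restricting solutions, with the local system of the restricted connection.
\end{enumerate}

To check regularity we use a theorem of Kedlaya \cite{Ke3}. It says that the irregularity of a meromorphic connection on a regular scheme such as $\bbP^1_R$ defines a nef b-divisor. A nef b-divisor is bounded above by its trace on any regular model \cite[\S1.4]{Ke3}. Consequently:

\begin{enumerate}[label=(\alph*),start=4]
\item A connection that is regular along every prime divisor of $\bbP^1_R$ is regular along every divisor over $\bbP^1_R$. The same then holds after a generically finite base change.
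\end{enumerate}

\subsection{Independence of the arc}

Let $Y$ be tame and fix a generic arc. After rescaling, $\kappa$ has entries in $\cO$ and $\Phi$ has a logarithmic pole at $\eps=0$. By Lemma \ref{lem:local} and (d), the connection $\cV(Y)$ is regular along every divisor over $\bbP^1_\cO$.

Choose a regular semistable model of $\bbP^1_K$ on which $\infty$ and the eigenvalues of $\kappa$ become disjoint sections. Let $D$ consist of the closed fiber and the eigenvalue sections. The Kato--Nakayama space of this model fibers over the circle of arguments of $\eps$. A fiber $\Sigma$ is a sphere with one hole for each eigenvalue, and it has the base point $\infty$. The stalk of $L$ at $\infty$ is $V$. We obtain the \textbf{monodromy representation}
\[
\pi_1(\Sigma,\infty)\longrightarrow\GL(V).
\]
A change of model only collapses annuli and discs in $\Sigma$, so it does not affect this representation.

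\begin{proposition}\label{prop:indep}
Let $Y$ be tame. For any two generic arcs there is an identification of the two pointed spheres with holes which identifies the monodromy representations in $\GL(V)$.
\end{proposition}

\begin{proof}
For each arc, translate $\lambda$ so that $\tau_0=0$, and absorb $\tau_1$ into $Q$. After a small rescaling, the remaining components of $\tau$ have positive valuation and the valuation of $Q$ is still ample.

Choose integral ample classes $\omega_1,\dots,\omega_m$ spanning $N^1(Y)_\Q$, so that the valuations of both arcs are positive combinations of them. Let $t$ be coordinates on the Hodge classes of degree at least $4$, and put
\[
R=\C\dbb{x_1,\dots,x_m,t},\qquad Q^\beta=\prod_j x_j^{\omega_j\cdot\beta}.
\]
Both arcs come from local homomorphisms $R\to\cO$. Their generic points lie in the open set $U\subset\Spec R$ where $\prod x_j\neq0$ and $\kappa\in\cK^\circ(Y)$.

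On $\bbP^1_R$ the connection $\cV(Y)$ has logarithmic poles along $x_j=0$ and no pole along $\lambda=\infty$. It is regular along $\det(\lambda-\kappa)=0$ by Lemma \ref{lem:local}. So (d) applies.

Normalize $\Spec R$ in the field generated by the eigenvalues. This cover is \'etale over $U$. Resolve its singularities, and the map to the moduli space of stable curves given by the eigenvalues and $\infty$. We obtain a regular integral scheme $B$, projective over $R$ and finite \'etale over $U$, with a normal crossings boundary over the complement of $U$. It carries a split semistable model $C\to B$ of the marked line. We may take $C$ regular by \cite[Proposition 3.6]{dJ}. If there is only one eigenvalue, take $C=\bbP^1_B$.

The map $C^{\log}\to B^{\log}$ is a fiber bundle of spheres with holes. The local system $L$ lives on its total space, and along the section $\infty$ it is the constant sheaf $V$. The closed fiber of $B$ is connected, because $B$ is integral and proper over a complete local ring. Hence $B^{\log}$ is connected, and all fibers have the same monodromy representation.

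Both arcs lift to $B$ by properness. By (a), the representation of each arc is that of a fiber of $C^{\log}\to B^{\log}$.
\end{proof}

A \textbf{distinguished system} is a system of simple paths in $\Sigma$, disjoint away from $\infty$, from $\infty$ to each of the holes. The associated loops generate $\pi_1(\Sigma,\infty)$. A path to a reflective eigenvalue gives an involution of $V$. We call its $(-1)$-eigenspace a \textbf{root space}. Changing the path moves the root space by an element of the monodromy group.

\section{The blowup formula}\label{sec:blow}

Let $W$ be a rationally connected fivefold, and let $\varphi\colon\tW\to W$ be the blowup along a smooth connected $Z$ of codimension $r\geq2$. Write $\jmath\colon E\to\tW$ for the exceptional divisor, $\pi\colon E\to Z$ for the projection, and $\ell$ for a line in a fiber of $\pi$. Note that $M(Z)=0$ when $r\geq4$.

\subsection{Iritani's decomposition}

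Iritani works over the Novikov ring of $W$, extended by roots of the variable $\mathfrak q$ of $\ell$. His formulas are homogeneous and $\mathfrak q$ has nonzero degree, so we may set $\mathfrak q=1$. The Novikov variables of $\tW$ and $Z$ are then obtained from those of $W$ by pushing curves forward. We restrict his result to Hodge parameters and transcendental classes.

\begin{theorem}[Iritani {\cite[Theorem 5.18]{Ir1}, \cite[Proposition 8, Corollary 11]{Ir2}}]\label{thm:iritani}
There are formal functions $\tau\in\Hdg(W)$ and $\varsigma_1,\dots,\varsigma_{r-1}\in\Hdg(Z)$ of $Q$ and $\tilde\tau\in\Hdg(\tW)$, and an isomorphism
\[
\Psi\colon M(\tW)\longrightarrow M(W)\oplus M(Z)^{\oplus(r-1)}
\]
with entries in $\C\dbb{z,Q,\tilde\tau}$, with the following properties.
\begin{enumerate}
\item $\Psi$ identifies the quantum connection of $\tW$ at $\tilde\tau$ with the sum of those of $W$ at $\tau$ and of $Z$ at the $\varsigma_i$, in the directions $z$, $Q$ and $\tilde\tau$.
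\item The Jacobian of $\tilde\tau\mapsto(\tau,\varsigma_1,\dots,\varsigma_{r-1})$ is invertible.
\item At $Q=\tilde\tau=0$ we have $\tau\in H^{\geq4}(W)$. The $H^0$-components of the $\varsigma_i$ are distinct and nonzero there. For $r=2$ the component equals $-1$.
\item At $z=Q=\tilde\tau=0$, the $M(W)$-component of $\Psi(\varphi^*x)$ is $x$ plus terms of higher cohomological degree.
\end{enumerate}
\end{theorem}

Choose a basis $\omega_j$ of $N^1(W)_\Q$ consisting of integral ample classes. Put $R_0=\C\dbb{x,\tilde\tau}$, with $Q^\beta=\prod x_j^{\omega_j\cdot\beta}$. A local homomorphism $R_0\to\cO$ with all $x_j\neq0$ defines arcs for $W$ and $Z$; let $\omega$ be the valuation of $Q$. It also defines an arc for $\tW$, since $\varphi^*\omega+s\,c_1(\tW)$ is ample for small $s>0$. We call it a \textbf{blowup arc} if all these arcs are generic.

\begin{lemma}\label{lem:dense}
Blowup arcs exist, and they are Zariski dense in $\cK(W)$ and in $\cK(\tW)$.
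\end{lemma}

\begin{proof}
Arcs can avoid any hypersurface in $\Spec R_0$. So it suffices to show that the maps from $\Spec R_0$ to $\cK(W)$, $\cK(Z)$ and $\cK(\tW)$ are dominant. A nonzero function on one of these varieties gives a nonzero series of the form \eqref{eq:series}.

For $W$ and $Z$, use $(\tau,\varsigma_i)$ as formal coordinates. Only finitely many effective classes lie over a given class of $W$, and the exponentials $e^{\tau_1\cdot\beta}$ are linearly independent over the polynomials. So the series remains nonzero in $R_0$. For $\tW$ we may take the function homogeneous under rescaling, and setting $\mathfrak q=1$ is injective on homogeneous series.
\end{proof}

\subsection{Comparison of the second structure connections}

Fix a blowup arc. In this subsection $Y$ stands for $W$, or for $Z$ when $r=2$. Operators of $\tW$ carry a tilde, except for the projector $p$. Put
\[
u_W=0,\quad U_W=\varphi^*V(W),\qquad u_Z=-1,\quad U_Z=\jmath_*\pi^*V(Z).
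\]
Let $F=\sum F_kz^k$ be the restriction of $\Psi^{-1}$ to $M(Y)$. From now on $\Phi$ is contracted with $\delta=\eps\partial_\eps$. The horizontality of $F$ says that, with $F_{-1}=0$,
\begin{align}
\tk F_{k+1}-F_{k+1}\kappa&=kF_k+\widetilde\mu F_k-F_k\mu,\label{eq:hz}\\
\widetilde\Phi F_{k+1}-F_{k+1}\Phi&=-\delta F_k.\label{eq:he}
\end{align}
Modulo $\eps$, we have $\kappa\equiv u_Y+c_1(Y)$, $\Phi\equiv\omega|_Y$ and $\widetilde\Phi\equiv\varphi^*\omega$, where the classes act by cup product. In particular
\begin{equation}\label{eq:pPhi}
p\,\Phi\equiv0,\qquad p\,\widetilde\Phi\equiv0\pmod\eps.
\end{equation}

Only multiples $d\ell$ contribute to $\tk$ modulo $\eps$. Two-pointed stable maps of class $d\ell$ have virtual dimension $4+d(r-1)$. They evaluate into $E\times_ZE$, which has dimension $3+r$. So only $d=1$ contributes, and these lines are unobstructed. Therefore
\[
\tk\equiv c_1(\tW)+(r-1)\,\jmath_*\pi^*\pi_*\jmath^*\pmod\eps.
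\]
This gives the following description modulo $\eps$.
\begin{itemize}
\item If $r=2$, then $V(\tW)=U_W\oplus U_Z$ and $p\tk=-\Pi p$, where $\Pi$ is the projector onto $U_Z$.
\item If $r\geq3$, then $M(W)$ restricts to zero on $Z$. So $\varphi^*M(W)$ and its orthogonal complement are preserved by $\tk$ and $\widetilde\mu$. On the first, $\tk$ is cup product with $\varphi^*c_1(W)$. On the second it is invertible, by Theorem \ref{thm:iritani}(3).
\end{itemize}

\begin{lemma}\label{lem:H}
Modulo $\eps$, the map $pF$ is independent of $z$ and kills $V'(Y)$. It induces an isomorphism $H\colon V(Y)\to U_Y$. For $Y=W$ we have $H=\varphi^*$.
\end{lemma}

\begin{proof}
Work modulo $\eps$. There are no nonzero horizontal maps between formal connections in $z$ whose leading terms have no common eigenvalue. By the description above, $pF$ thus takes values in $U_Y\dbb z$, and $p\tk F=u_Y\,pF$.

Equations \eqref{eq:he} and \eqref{eq:pPhi} give $pF\circ\omega=0$. By hard Lefschetz, $pF$ kills $V'(Y)$. Now apply $p$ to \eqref{eq:hz} and restrict to $V(Y)$. The left side vanishes, and the right side is $k\,pF_k$. So $pF$ is independent of $z$.

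Since $\Psi$ is invertible, $H$ is surjective onto $U_Y$, hence bijective. Finally, apply $p\Psi^{-1}$ to $\Psi(\varphi^*x)$ and take the component in $U_W$. The summands $M(Z)$ do not contribute to this component. Theorem \ref{thm:iritani}(4) then gives $Hx=\varphi^*x$.
\end{proof}

\begin{lemma}\label{lem:Theta}
Let $A=\C\dbb{\eps,\lambda-u_Y}$. There is an $A$-linear map $\overline\Theta\colon V(Y)\otimes A\to V(\tW)\otimes A$ with the following properties.
\begin{enumerate}
\item It is a morphism of connections $\cV(Y)\to\cV(\tW)$, and $\overline\Theta\equiv H\pmod\eps$.
\item If $\kappa y=uy$, then $\overline\Theta|_{\lambda=u}(py)=pF_0y$.
\end{enumerate}
\end{lemma}

\begin{proof}
We let $z$ act as integration in $\lambda$. Define
\[
J_0=1,\qquad J_k=(k+\tfrac12-\mu)^{-1}(\lambda-\kappa)J_{k-1},\qquad\Theta=\sum_{k\geq0}F_kJ_k .
\]
Modulo the maximal ideal of $A$, the operator $\lambda-\kappa$ equals $-c_1(Y)$. It maps $V$ to $V'$ and kills $V'$. So $J_k$ lies in the $\lfloor k/2\rfloor$-th power of that ideal, and $\Theta$ converges.

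Let $I$ be a solution of $\cM(Y)$. Put $I_k=J_kI$ and $I_{-1}=\partial_\lambda I$. Induction on $k$, using \eqref{eq:flat}, gives for $k\geq0$
\[
(\lambda-\kappa)I_{k-1}=(k+\tfrac12-\mu)I_k,\qquad\partial_\lambda I_k=I_{k-1},\qquad\delta I_k=-\Phi I_{k-1}.
\]
Put $\tilde I=\Theta I$. By \eqref{eq:hz},
\[
(\lambda-\tk)\partial_\lambda\tilde I=\sum_kF_k(k+\tfrac12-\mu)I_k-\sum_k(kF_k+\widetilde\mu F_k-F_k\mu)I_k=p\tilde I .
\]
In the same way \eqref{eq:he} gives $\delta\tilde I=-\widetilde\Phi\,\partial_\lambda\tilde I$. So $\Theta$ is a morphism $\cM(Y)\to\cM(\tW)$. By Lemma \ref{lem:H}, $p\Theta\equiv Hp\pmod\eps$.

For a constant vector $y\in V'(Y)$, the section $s=p\Theta y$ of $\cV(\tW)$ is horizontal and divisible by $\eps$. It satisfies $\delta s=-p\widetilde\Phi\widetilde Gs$. If $s$ had exact order $m>0$ in $\eps$, the left side would have order $m$, and the right side would have higher order by \eqref{eq:pPhi}. So $s=0$.

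Hence $p\Theta=\overline\Theta p$ for a map $\overline\Theta$ satisfying (1). If $\kappa y=uy$, then $J_ky$ vanishes at $\lambda=u$ for all $k\geq1$. This gives (2).
\end{proof}

\subsection{Root spaces of a blowup}

Say that the center $Z$ is \textbf{active} if $h^{2,0}(Z)>0$ and $Z$ is a surface or a uniruled threefold.

\begin{proposition}\label{prop:roots}
The fivefold $W$ is tame if and only if $\tW$ is tame. In that case, for a blowup arc, there are distinguished systems for $W$ and $\tW$ such that the root spaces of $\tW$ are:
\begin{enumerate}
\item the spaces $\varphi^*\mathsf R$, where $\mathsf R$ runs through the root spaces of $W$;
\item two copies of $\jmath_*\pi^*H^2_\tr(Z)$, if $Z$ is active.
\end{enumerate}
\end{proposition}

\begin{proof}
At $z=0$, the map $\Psi$ conjugates $\tk$ to the sum of the operators $\kappa$ of the summands. Eigenvalues from different summands are distinct modulo $\eps$. We first compare their types.

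Suppose $\kappa$ is scalar on a generalized eigenspace. Composing \eqref{eq:hz} for $k=0$ with the spectral projectors on both sides gives $\widetilde P\widetilde\mu\widetilde PF_0=F_0P\mu P$. So an eigenvalue is reflective for $\tW$ exactly when it is reflective for its summand. This also applies when $Z$ is a surface. There $\mu=0$, and $\kappa$ is scalar on $H^2_\tr(Z)$ by the divisor axiom. Thus a surface with $p_g>0$ contributes two reflective eigenvalues, of multiplicity $\dim H^2_\tr(Z)$.

Next, $\overline\Theta|_{\lambda=u}$ is injective, since its reduction is $H$. By Lemma \ref{lem:Theta}(2), an eigenvector $y$ lies in $V'(Y)$ exactly when $F_0y$ lies in $V'(\tW)$. So apparent eigenvalues correspond as well. Lemmas \ref{lem:threefold} and \ref{lem:dense} now prove the first assertion.

Suppose both fivefolds are tame. Choose the semistable model for $\tW$ so that it dominates $\bbP^1_\cO$, and so that the reductions of the eigenvalues are blown up. The sphere $\Sigma$ is then the union of an outer part and of one disc with holes for each nonzero summand. The outer part is the closed fiber $\bbP^1_\C$ with these points replaced by circles. The disc over $u_Y$ also occurs in the sphere of $Y$, where it contains all the holes.

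By \eqref{eq:pPhi}, neither $\cV(Y)$ nor $\cV(\tW)$ has a pole along the outer component. By \S\ref{ssec:RH}(c), their local systems on the outer part are computed modulo $\eps$. For $x\in V(Y)$, the solutions there with values $x$ and $Hx$ at infinity are
\[
(\lambda-u_Y)\,x\qquad\text{and}\qquad(\lambda-u_Y)\,Hx .
\]
Apply \S\ref{ssec:RH}(a) to the pullback of the model to $\Spec A$. The map $\overline\Theta$ gives an injection of local systems on the disc over $u_Y$. Since $\overline\Theta\equiv H$, on the boundary circle it sends the first solution to the second.

Choose a distinguished system by first joining $\infty$ to each disc and then choosing paths inside the discs. For a reflective eigenvalue of $Y$ with root space $\mathsf R$, the root space of $\tW$ contains $H(\mathsf R)$. The two spaces have the same dimension by Lemma \ref{lem:local}(2), so they are equal.

For $Y=W$ this gives (1). For a uniruled threefold $Z$, both root spaces of $Z$ equal $V(Z)$ by Lemma \ref{lem:threefold}, and we get (2). A non-uniruled threefold contributes no root space.

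It remains to treat a surface $Z$ with $p_g>0$. Each of its two discs has a single hole, so the loop around it can be drawn in the outer part. Modulo $\eps$, the connection $\cV(\tW)$ is the direct sum of connections on $U_W$ and on $\jmath_*\pi^*H^2_\tr(Z)$. The first is singular only at $\lambda=0$. The root space is therefore contained in the second summand, and equals it by dimension.
\end{proof}

\section{Integral atoms of fivefolds}\label{sec:atoms}

\subsection{The lattice formula}

Let $W$ be a rationally connected fivefold. Equip $V=H^4_\tr(W)$ with the possibly degenerate form $\langle x,x'\rangle=\frac12\int_Wc_1(W)xx'$.

\begin{definition}\label{def:integral}
A subspace $\mathsf R\subset V$ is \textbf{integral} if the following hold.
\begin{enumerate}
\item It is the complexification of a rational sub-Hodge structure, and $\langle\ ,\ \rangle$ is nondegenerate on it.
\item The map $\rho\colon V'\to\mathsf R$, defined by $\langle\rho(y),x\rangle=(y,x)$ for $x\in\mathsf R$, sends $H^6_\tr(W,\Z)$ into $H^4_\tr(W,\Z)$.
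\end{enumerate}
Its \textbf{lattice} is the integral Hodge structure $\mathsf R\cap H^4_\tr(W,\Z)$ with the form $\langle\ ,\ \rangle$.
\end{definition}

The orthogonal reflection in an integral subspace, and its transpose on $V'$, are
\[
x\longmapsto x-\rho(c_1x),\qquad y\longmapsto y-c_1\rho(y).
\]
They are automorphisms of the integral Hodge structures $H^4_\tr(W,\Z)$ and $H^6_\tr(W,\Z)$. Such a reflection therefore carries any integral subspace to an integral subspace with an isomorphic lattice.

\begin{definition}
The fivefold $W$ is \textbf{integrally tame} if it is tame and, for some generic arc and some distinguished system, all root spaces are integral. The lattices of these root spaces are the \textbf{integral atoms} of $W$. The \textbf{lattice formula} $\LF(W)$ is their sum in the free abelian group on Hodge isometry classes.
\end{definition}

\begin{lemma}\label{lem:welldef}
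If $W$ is integrally tame, then all root spaces of all generic arcs are integral, and $\LF(W)$ does not depend on any choice.
\end{lemma}

\begin{proof}
The monodromy preserves $\langle\ ,\ \rangle$ by Lemma \ref{lem:local}(1). An isometric involution with a nondegenerate $(-1)$-eigenspace is the orthogonal reflection in that space. Apparent eigenvalues have trivial monodromy. So the monodromy group of the given arc is generated by reflections in integral subspaces. A change of path therefore preserves the integrality of a root space and the class of its lattice. Proposition \ref{prop:indep} extends this to all generic arcs.
\end{proof}

\subsection{Additivity}

\begin{theorem}\label{thm:add}
Let $\tW$ be the blowup of a rationally connected fivefold $W$ along a smooth connected center $Z$. Then $W$ is integrally tame if and only if $\tW$ is. In that case
\[
\LF(\tW)-\LF(W)=
\begin{cases}
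2\,[T(S)(-1)]&\text{if $Z$ is active},\\
0&\text{otherwise}.
\end{cases}
\]
Here $S=Z$ if $Z$ is a surface, and $S$ is the base of the maximal rationally connected fibration if $Z$ is a threefold.
\end{theorem}

\begin{proof}
By Lemma \ref{lem:welldef} we may use a blowup arc and the root spaces of Proposition \ref{prop:roots}.

The map $\varphi^*$ is a primitive embedding of integral Hodge structures. It preserves $\langle\ ,\ \rangle$, because $\varphi_*c_1(\tW)=c_1(W)$. The map $\rho$ of $\varphi^*\mathsf R$ is $\varphi^*\rho\,\varphi_*$, and $\varphi_*$ is surjective on integral transcendental classes. Hence $\mathsf R$ is integral if and only if $\varphi^*\mathsf R$ is, and their lattices are isomorphic.

Suppose $Z$ is active. Let $e=\jmath_*\pi^*f^*\colon T(S)\to H^4_\tr(\tW,\Z)$, where $f$ is the identity if $Z$ is a surface. By Lemma \ref{lem:threefold} and the classical blowup formula, $e$ identifies $T(S)$ with the integral classes of the new root space. We claim that
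\[
\langle e\sigma,e\sigma'\rangle=-\sigma\cdot\sigma'.
\]
If $Z$ is a surface, this follows from $\int c_1(\tW)\,E=-2$ on a fiber $\bbP^2$ of $\pi$. If $Z$ is a threefold, the class $f^*\sigma\cup f^*\sigma'$ equals $(\sigma\cdot\sigma')[F]$ for a general fiber $F$ of $f$, and
\[
\int_{\pi^{-1}(F)}c_1(\tW)\,E=-c_1(W)\cdot F+c_1(N_{Z/W})\cdot F=-c_1(Z)\cdot F=-2.
\]
This proves the claim.

The transpose $e^t$ is a composition of pullback and Gysin maps. So it sends $H^6_\tr(\tW,\Z)$ into $T(S)$. The map $\rho$ of the new root space is $-e\,e^t$, which is integral. Thus each of the two new root spaces is integral, with lattice $T(S)(-1)$.
\end{proof}

By weak factorization \cite{AKMW}, two birational smooth projective varieties are joined by a chain of blowups and blowdowns of smooth projective varieties along smooth centers. Rational connectedness is preserved along the chain. We obtain the following.

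\begin{corollary}\label{cor:bir}
Let $W$ and $W'$ be birational rationally connected fivefolds, with $W$ integrally tame. Then $W'$ is integrally tame, and $\LF(W)-\LF(W')$ is an integral combination of classes $[T(S)(-1)]$ of surfaces.\qed
\end{corollary}

\section{Obstructions to rationality after one stabilization}\label{sec:appl}

\subsection{Products with the projective line}

The next lemma needs no knowledge of the quantum cohomology of $X$. For other uses of monodromy in place of quantum computations, see \cite{BFGMP}.

\begin{lemma}\label{lem:product}
Let $X$ be a smooth cubic fourfold, or a rationally connected fourfold whose Hodge structure $T(X)_\Q$ has endomorphism algebra $\Q$. Then $X\times\bbP^1$ is integrally tame, and $\LF(X\times\bbP^1)=2\,[T(X)]$.
\end{lemma}

\begin{proof}
Write $T=T(X)$, and let $h$ be the point class of $\bbP^1$. Then $V=T_\C$ and $V'=T_\C\,h$, and $\langle\ ,\ \rangle$ is the intersection form of $T$.

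There is a group that acts irreducibly on $T_\C$, fixes the Hodge classes, and preserves the Gromov--Witten invariants of $X\times\bbP^1$. In the second case take the Hodge group. For a cubic take $\mathrm O(T_\C)$. Indeed, Gromov--Witten invariants are deformation invariant, and the monodromy group of cubic fourfolds is Zariski dense in the orthogonal group of the primitive cohomology \cite{Be}.

By Schur's lemma, self-adjointness and Lemma \ref{lem:local}(1), there are series $a$ and $c$ such that
\[
\kappa\,t=a\,t+2\,th,\qquad\kappa(th)=c\,t+a\,th\qquad(t\in T_\C).
\]
At $\tau=0$, the fibers of $X\times\bbP^1\to X$ contribute the coefficient $2$ to $c$. So $c\neq0$, and the eigenvalues are $a\pm\sqrt{2c}$. The operator $\mu$ exchanges the two eigenspaces. Both eigenvalues are therefore reflective, of multiplicity $\dim V$, and both root spaces equal $V$. This space is integral, since $\rho(th)=t$.
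\end{proof}

\subsection{Cubic fourfolds}

\begin{theorem}\label{thm:main}
Let $X$ be a smooth complex cubic fourfold such that $X\times\bbP^1$ is rational. Then $T(X)\cong T(S)(-1)$ as integral Hodge lattices, for a projective K3 surface $S$. Equivalently, $X\in\cC_d$ for some admissible $d$.

In particular, $X\times\bbP^1$ is irrational if $X$ is very general, or if $X$ is very general in a non-admissible Hassett divisor.
\end{theorem}

\begin{proof}
We have $M(\bbP^5)=0$, so $\LF(\bbP^5)=0$. By Lemma \ref{lem:product} and Corollary \ref{cor:bir}, $2\,[T(X)]$ is a combination of classes of surfaces in a free abelian group. Hence $T(X)\cong T(S)(-1)$ for some surface $S$, and $p_g(S)=h^{3,1}(X)=1$.

Morrison \cite[Theorem 1]{Mo} proved that the transcendental lattice of a projective surface with $p_g=1$ is Hodge isometric to that of a projective K3 surface. So we may take $S$ to be a K3 surface.

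The equivalence with the condition on $d$ is standard, and we recall the implication that we need. Up to sign, $T(X)$ is the transcendental part of the Mukai lattice of $X$ defined in \cite{AT}. Its orthogonal complement has the signature and discriminant form of $U\oplus\mathrm{NS}(S)$. By \cite[Corollary 1.13.3]{Ni} the two lattices are isomorphic, so the complement contains a hyperbolic plane $U$. By \cite[Theorem 3.1]{AT}, this happens exactly when $X$ lies in an admissible $\cC_d$.

The last assertion follows because the $\cC_d$ are countably many distinct irreducible divisors \cite{Ha}.
\end{proof}

For example, $\cC_8$ is not admissible. So $X\times\bbP^1$ is irrational for a very general cubic $X$ containing a plane.

\begin{theorem}\label{thm:cancel}
Let $X$ and $X'$ be smooth cubic fourfolds such that $X\times\bbP^1$ and $X'\times\bbP^1$ are birational.
\begin{enumerate}
\item If $X$ lies in no admissible Hassett divisor, then $T(X)$ and $T(X')$ are Hodge isometric.
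\item If $X$ lies in no Hassett divisor, then $X\cong X'$.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) The difference $2\,[T(X)]-2\,[T(X')]$ is a combination of classes of surfaces. By the proof of Theorem \ref{thm:main}, $[T(X)]$ is not such a class. So it equals $[T(X')]$.

(2) Now $T(X)$ is the whole primitive lattice, of rank $22$. By (1) the same holds for $X'$. The discriminant group of this lattice is $\Z/3$. After a change of sign, the isometry therefore extends to a Hodge isometry $H^4(X,\Z)\cong H^4(X',\Z)$ that preserves the square of the hyperplane class. The global Torelli theorem \cite{Vo} gives $X\cong X'$.
\end{proof}

\subsection{Further consequences and limitations}

\begin{corollary}
Let $X$ be a cubic fourfold lying in no admissible Hassett divisor, or a very general Gushel--Mukai fourfold. Then $X\times\bbP^1$ is not birational to $Y\times\bbP^2$ for any threefold $Y$. In particular it is irrational.
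\end{corollary}

\begin{proof}
Such a $Y$ would be rationally connected, so $M(Y\times\bbP^2)=0$. As above, $T(X)$ would be $T(S)(-1)$ for a K3 surface $S$. For the cubic this is excluded by hypothesis. A very general Gushel--Mukai fourfold has $h^{3,1}=1$, and its lattice $T(X)$ has rank $22$ and endomorphism algebra $\Q$, because the period map is dominant \cite{DIM}. So Lemma \ref{lem:product} applies. But $T(S)$ has rank at most $21$.
\end{proof}

\begin{remark}\label{rem:limit}
The method stops at one stabilization. In a sixfold, $X$ itself can be the center of a blowup, so its atom is no longer excluded for reasons of dimension. The analogous step does fail for some threefolds. There are irrational threefolds whose product with $\bbP^2$ is rational \cite{SB}, and there are stably rational smooth cubic threefolds \cite{TZ}. Whether a very general cubic fourfold is stably rational remains open.
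\end{remark}

\end{document}
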